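\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BA}{\mathbb A}
\newcommand{\BX}{\mathbb X}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fB}{\mathfrak B}
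\newcommand{\bO}{\breve{\mathcal O}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[$p$-adic nowhere density of Hecke orbits]{$p$-adic nowhere density of Hecke orbits on Harris--Taylor Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the full adelic Hecke orbit of any subvariety of positive codimension in a Harris--Taylor Shimura variety is nowhere dense in the set of $\BC_p$-points, at every split place and every level. This proves, for these varieties, the $p$-adic nowhere density conjecture for Hecke orbits. We deduce it from a theorem on isogenies in universal families of one-dimensional $p$-divisible groups, which applies to all Newton strata at once.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
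\tableofcontents

\section{Introduction}

\subsection{The general set-up}
The Hecke orbit of a single point of a Shimura variety is dense in the complex topology. In the $p$-adic topology the opposite is expected, even for the orbit of a hypersurface. Let $\Sh_U$ be a Shimura variety of Hodge type for a group $G$, base changed to $\BC_p$, and let $Z\subset \Sh_U$ be a closed subvariety with $\dim Z<\dim\Sh_U$. The \emph{Hecke orbit} of $Z$ is the union of the sets $T_g(Z)(\BC_p)$ for all $g\in G(\BA_f)$, where $T_g$ is the Hecke correspondence of $g$. Correspondences at $p$ are included. The \emph{$p$-adic nowhere density conjecture} predicts that the closure of this set in $\Sh_U(\BC_p)$ has empty interior. This folklore conjecture was formulated in print by Fu \cite[Conj.~1.3]{Fu1}. For the Torelli locus it would be a strong local form of the existence of abelian varieties isogenous to no Jacobian \cite{CO}, \cite{Ts}, \cite{MZ}.

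The first evidence comes from the theorem of Maulik--Poonen \cite{MP} on jumps of the Picard number. In the case of good reduction, it applies to points and to subvarieties along which the abelian scheme has extra endomorphisms. According to \cite{Fu2}, Engel and Shankar have treated Shimura subvarieties by the same method. For arbitrary $Z$, Fu \cite{Fu2} recently proved the conjecture for the unitary Shimura varieties that are globally uniformized by products of Drinfeld spaces. There the group is compact modulo its center at the uniformizing places, and a single uniformization controls all Hecke translates of $Z$.

In this paper we prove the conjecture, for arbitrary $Z$, for the Shimura varieties of Harris--Taylor \cite{HT}. These have neither of the two properties just mentioned. The group at $p$ has a factor $\GL_n(F)$, the special fiber has $n$ Newton strata, and the Hecke translates of a small ball are expanded or contracted at unrelated rates in different directions. We do not prove the conjecture for general Shimura varieties of Hodge type; see \S\ref{s:questions}.

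\subsection{Main results}
Let $\Sh_U$ be a Harris--Taylor Shimura variety. It is attached to a unitary group of signature $(1,n-1)$ at one real place and definite at the others, and has dimension $n-1$. We base change it to $\BC_p$ at a split place above $p$, see \S\ref{sss:HT}. There is no restriction on $p$, on the ramification of this place, or on the level at $p$.

\begin{theorem}\label{mainIntro}
Let $Z\subset\Sh_U$ be a closed subvariety over $\BC_p$ with $\dim Z<n-1$. Then the Hecke orbit of $Z$ is nowhere dense in $\Sh_U(\BC_p)$.
\end{theorem}

The proof only involves the $p$-divisible group. Let $F/\BQ_p$ be finite, with ring of integers $\CO$. Let $\CG\to\CS$ be a family of one-dimensional $p$-divisible $\CO$-modules of height $n$, over a base of finite type, which is everywhere a universal deformation. Call an isogeny between two fibers over $\CO_{\BC_p}$ \emph{admissible} if it is constant modulo some element of the maximal ideal. Isogenies that come from abelian schemes are admissible. Precise definitions are in \S\ref{ss:families}.

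\begin{theorem}\label{pdivIntro}
Let $Z\subset \CS_{\BC_p}$ be a closed subvariety with $\dim Z<n-1$. The points $x\in\CS(\CO_{\BC_p})$ for which $\CG_x$ has an admissible isogeny to $\CG_z$, for some integral point $z$ of $Z$, form a nowhere dense set.
\end{theorem}

\subsection{Discussion of the proofs}
Suppose that the orbit is dense in a ball. We choose points $x_m$ of the orbit which converge, in the sense of Berkovich, to a point whose value group has the largest possible rational rank, namely $n$. Each $x_m$ is isogenous to a point $z_m$ of $Z$. The reductions of the $z_m$ may all be different. We trivialize the $p$-divisible group over a large cover of the subvariety along which they accumulate, as in the construction of Igusa varieties in \cite{HT}. This gives a \emph{single} nonzero power series which vanishes on the Lubin--Tate and Serre--Tate coordinates of almost all the $z_m$.

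These coordinates need not converge. For example, if $q=1+w$ is a Serre--Tate parameter, an isogeny can replace $w$ by $q^{1/p^b}-1$, whose valuation is of the order of $p^{-b}$. We sort the coordinates by the order of magnitude, or \emph{scale}, of their valuations. To each scale belongs an ultraproduct of rescaled copies of $\BC_p$, in which the coordinates of that scale have topologically nilpotent nonzero limits.

The main point is Proposition \ref{rankProp}: $r$ independent points of the formal group at a given scale cannot be defined, along with the group, over a field of rational rank less than $r$. To prove it we use Lubin's lifts of Frobenius \cite{Lu} to pass from any scale to characteristic $0$. There the isogenies converge to a nonzero homomorphism of formal groups, possibly of different heights, and we count parameters with the results of Scholze--Weinstein \cite{SW} and Weinstein \cite{We}. On the other hand, by Abhyankar's inequality \cite{Ab}, a formal relation among $r$ coordinates forces the rank below $r$. Induction on the scale then shows that no relation exists.

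Coordinates which tend to zero are removed beforehand by a Noetherian argument on ideals of coefficients, of a kind familiar from Denef--van den Dries \cite{DD}. The use of ultrapowers to compare a field with its tilt appears in work of Jahnke--Kartas \cite{JK}.

\subsection{Organization}
In \S\ref{s:pre} we fix notation, recall what we need on one-dimensional formal groups and their periods, and introduce the ultraproducts. The results are stated and proved in \S\ref{s:thms}. Some open questions are collected in \S\ref{s:questions}.

\section{Definitions and preliminaries}\label{s:pre}

\subsection{General assumptions and notation}
We write $C=\BC_p$ and $k=\overline\BF_p$. We fix a finite extension $F\subset C$ of $\BQ_p$, with ring of integers $\CO$, uniformizer $\varpi$ and residue field $\BF_q$. The completed maximal unramified extension of $\CO$ is $\bO\subset\CO_C$. We normalize the valuation of $C$ by $v(\varpi)=1$. Throughout, $n\geq2$.

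A \emph{geometric field} is an algebraically closed field $K$ which is complete for a nontrivial real valuation $v$ of residue characteristic $p$. We write $\fm_K\subset\CO_K$ for the maximal ideal, and $\fa_c=\{v\geq c\}$ for $c>0$. The tilt $K^\flat$ is the geometric field of characteristic $p$ with $\CO_{K^\flat}=\varprojlim_{x\mapsto x^p}\CO_K/\fa_c$, for any real number $0<c\leq v(p)$. It contains $k$ and has the same value group as $K$. If $K$ has characteristic $p$, then $K^\flat=K$. If $K$ has characteristic $0$, then it contains $C$, and tilting is a bijection between the geometric fields between $C$ and $K$ and those between $C^\flat$ and $K^\flat$. See \cite{Sch}.

The subfield of $K$ \emph{generated} by a subset will always mean the smallest closed and algebraically closed subfield containing it. The \emph{rank} of $K$ is $\rk K=\dim_\BQ v(K^\times)$.

\begin{lemma}\label{rankLemma}
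Let $K_0\subset K$ be geometric fields, with $K_0$ of finite rank.

a) The subfield generated by $K_0$ and $r$ elements of $K$ has rank at most $\rk K_0+r$.

b) If these elements lie in $\fm_K$ and form a zero of a nonzero power series over $\CO_{K_0}$, then the rank is at most $\rk K_0+r-1$.

c) If $A\subset\CO_K$ is a Noetherian local subring whose maximal ideal lies in $\fm_K$, then the subfield generated by $A$ has rank at most $\dim A$.
\end{lemma}

\begin{proof}
Algebraic closure and completion do not change the rational rank of a value group. So (a) and (c) are Abhyankar's inequalities \cite{Ab}. For (b), restrict the series to a closed polydisc of radius less than $1$ containing the zero. Its zero locus is an affinoid of dimension at most $r-1$. Now use Noether normalization and (a).
\end{proof}

\begin{lemma}\label{gauss}
Let $A$ be a flat and $\varpi$-adically separated $\bO$-algebra. Every nonzero element of $C\otimes_{\bO}A$ is a scalar multiple of an element of $\CO_C\otimes_{\bO}A$ whose image in $k\otimes_{\bO}A=A/\varpi$ is nonzero. In particular, if $A/\varpi$ is a domain, so is $C\otimes_{\bO}A$.
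\end{lemma}

\begin{proof}
The element lies in $C\otimes A'$, where $A'$ is the intersection of $A$ with a finite-dimensional subspace of $A[1/\varpi]$. Since $\bO$ is complete and $A'$ is separated, $A'$ is finite free. Also $A'/\varpi\subset A/\varpi$. Expand in a basis of $A'$ and divide by a coefficient of least valuation.
\end{proof}

\subsection{Universal families and Shimura varieties}\label{ss:families}
By an \emph{$\CO$-module} over an $\bO$-scheme we mean a one-dimensional $p$-divisible group with an action of $\CO$ which induces the structure map on the Lie algebra. Formal $\CO$-modules are defined similarly, and come with a coordinate. The height of such a module is its height as a group divided by $[F:\BQ_p]$. Isogenies of modules are $\CO$-linear. In characteristic $0$, the logarithm is normalized by $\log'(0)=1$. It is $\CO$-linear, and $\log\varphi(P)=\varphi'(0)\log P$ for a homomorphism $\varphi$.

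\subsubsection{}\label{sss:univ}
A \emph{universal family} is an $\CO$-module $\CG$ of height $n$ over a smooth $\bO$-scheme $\CS$ of finite type and relative dimension $n-1$, with the following Serre--Tate property. If $A$ is an $\bO$-algebra in which $\varpi$ is nilpotent and $I\subset A$ is a nilpotent ideal, then the lifts to $A$ of a point $s\in\CS(A/I)$ correspond bijectively to the deformations of $\CG_s$ to $A$.

Let $x,z\in\CS(\CO_C)$, with reductions $\bar x,\bar z\in\CS(k)$. For small $\epsilon>0$, the restrictions of $\CG_x$ and $\CG_z$ to the $k$-algebra $\CO_C/\fa_\epsilon$ are the base changes of $\CG_{\bar x}$ and $\CG_{\bar z}$. An isogeny $\CG_x\to\CG_z$ is \emph{admissible} if, for some such $\epsilon$, its restriction is the base change of an isogeny $\CG_{\bar x}\to\CG_{\bar z}$.

\subsubsection{}\label{sss:coord}
We recall the local coordinates of \cite[Prop.~1.7, 4.2, 4.3, 4.5]{Dr}. Every $\CO$-module of height $n$ over $k$ is isomorphic to
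\[
\BX=\CH\times(F/\CO)^e,\qquad h+e=n,
\]
where $\CH$ is a formal $\CO$-module with $[\varpi](T)=T^{q^h}$. We call $h\geq1$ the \emph{connected height}. Let $\CU$ be the universal deformation of $\CH$, over $R_0=\bO[[u_1,\dots,u_{h-1}]]$. The ring $R_1$ classifying Drinfeld bases $Y_1,\dots,Y_h$ of $\CU[\varpi]$ is finite free over $R_0$. It is a regular local ring, and $Y_1,\dots,Y_h$ is a regular system of parameters.

The universal deformation of $\BX$ lives over $R_0[[w_1,\dots,w_e]]$. Here the $w_j$ are points of $\CU$, and the homomorphism
\[
w:\CO^e\to\CU,\qquad w(a)=\textstyle\sum_j[a_j]w_j,
\]
has the usual description \cite{Ka}: over a nilpotent thickening, $w(a)$ is $\varpi^N$ times any lift of the section $\varpi^{-N}a$ of $\BX$, for $N\gg0$. Sums of points are always taken in the formal group.

Hence an isomorphism $\CG_y\simeq\BX$, for $y\in\CS(k)$, identifies the \emph{residue polydisc} of $y$ in $\CS(\CO_C)$ with $\fm_C^{n-1}$. For $x$ in this polydisc, let $\CA_x$ be the specialization of $\CU$ at $u(x)$, and set
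\[
\CL_x=\sum_{j=1}^eF\cdot\log_{\CA_x}w_j(x)\subset C .
\]

\begin{lemma}\label{logs}
An admissible isogeny $\CG_x\to\CG_z$ induces an isogeny $\varphi:\CA_x\to\CA_z$ with $\CL_z=\varphi'(0)\CL_x$.
\end{lemma}

\begin{proof}
The connected heights agree, and $\varphi$ is the map on connected parts. Modulo some $\fa_\epsilon$ the isogeny is an endomorphism of $\BX$ defined over $k$. It is therefore the product of an endomorphism of $\CH$ and a matrix $\gamma\in M_e(\CO)$ with $\det\gamma\neq0$. The description of $w$ gives $\varphi(w_x(a))=w_z(\gamma a)$. Take logarithms.
\end{proof}

\subsubsection{}\label{sss:HT}
We use the Shimura varieties of \cite[\S I.7, \S III.1]{HT}. Let $\mathbf K$ be a CM field containing an imaginary quadratic field in which $p$ splits. Let $B$ be a central division algebra of dimension $n^2$ over $\mathbf K$, with a positive involution of the second kind. Let $G$ be the unitary similitude group attached to these data as in \emph{loc.\ cit.}, of signature $(1,n-1)$ at one real place and $(0,n)$ at the others. For sufficiently small $U\subset G(\BA_f)$, the Shimura variety of level $U$ is a smooth projective variety over $\mathbf K$ of dimension $n-1$. It parametrizes polarized abelian varieties with an action of $B$, up to isogeny, and a level structure.

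A \emph{split place} is a place $\fp\mid p$ of $\mathbf K$ at which $B$ splits. Fix one, take $F=\mathbf K_\fp\subset C$, and let $\Sh_U$ be the base change to $C$. Suppose that $U_0$ has the standard maximal component at $p$ and is sufficiently small away from $p$. By \cite[\S III.4]{HT}, $\Sh_{U_0}$ has a smooth projective model $\CS$ over $\bO$, with an abelian scheme $\mathbf A$. A rank one idempotent of $M_n(\CO)$ cuts out an $\CO$-module $\CG\subset\mathbf A[\fp^\infty]$ of height $n$. By the Serre--Tate theorem, $\CG\to\CS$ is a universal family; see \cite[Lem.~III.4.1]{HT} and its proof.

\subsection{Periods of formal groups}\label{ss:periods}
Let $K$ be a geometric field, and let $\CB$ be a one-dimensional commutative formal group law over $\CO_K$ whose reduction has finite height $H$. We also view $\CB$ as a connected $p$-divisible group. Its \emph{universal cover} is the $\BQ_p$-vector space
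\[
\widetilde\CB=\{(P_i)_{i\geq0}\ :\ P_i\in\fm_K,\ [p]P_{i+1}=P_i\}.
\]
In characteristic $0$, the kernel of $(P_i)\mapsto\log P_0$ is the rational Tate module $V(\CB)$.

\subsubsection{}\label{sss:lazard}
For small $\epsilon$, the law $\CB$ has \emph{exact} height $H$ over $\CO_K/\fa_\epsilon$: the series $[p](T)$ begins with a unit times $T^{p^H}$. By Lazard's theorem \cite{La}, the scheme of isomorphisms between two formal groups of exact height $H$ is a limit of finite \'etale covers of the base. The ring $\CO_K/\fa_\epsilon$ is strictly henselian. So over it two such groups are isomorphic, and the set of isomorphisms does not change when $K$ is enlarged.

Choose an isomorphism $\rho$ over $\CO_K/\fa_\epsilon$ from $\CB$ to the Honda law, which has $[p](T)=T^{p^H}$. The \emph{period} of $(P_i)\in\widetilde\CB$ is
\[
(\rho(P_i))_i\in\varprojlim_{x\mapsto x^{p^H}}\fm_K/\fa_\epsilon=\fm_{K^\flat}.
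\]
Universal covers do not change under reduction modulo $\fa_\epsilon$ \cite[Prop.~3.1.3]{SW}. Hence the period map $\widetilde\CB\to\fm_{K^\flat}$ is a bijection.

For $E\subset\widetilde\CB$, let $\Per(E)\subset K^\flat$ be the subfield generated by the periods of the elements of $E$. An endomorphism of the Honda law commutes with $T^{p^H}$, so its coefficients lie in $\BF_{p^H}$. Therefore $\Per(E)$ does not depend on $\rho$. For the same reason, if $\CB$ is a formal $\CO$-module and $E$ is an $F$-subspace, then $\Per(E)$ is generated by the periods of a basis of $E$.

\subsubsection{}\label{sss:SW}
Suppose that $K$ has characteristic $0$. We trivialize Tate twists by a choice of roots of unity in $C$. We need two results of Scholze--Weinstein.

\begin{itemize}
\item[(S1)] (\cite[Thm.~B]{SW}.) The Tate module with its Hodge--Tate filtration gives an equivalence between $p$-divisible groups over $\CO_K$ and pairs $(T,\ell)$, where $T$ is a finite free $\mathbb Z_p$-module and $\ell\subset T\otimes K$ is a subspace. Here $\ell$ is the Lie algebra tensored with $K$. The functor commutes with extension of the geometric field. In particular, homomorphisms do not change under such an extension.

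\item[(S2)] (\cite[Thm.~6.4.1]{SW}; see also \cite{We}.) Let $\mathbf H$ be a one-dimensional formal group of height $H$ over $k$. There is a determinant morphism of formal schemes $\delta:\widetilde{\mathbf H}^H\to\widetilde\mu_{p^\infty}$. Taking a deformation of $\mathbf H$ up to quasi-isogeny, with a basis of its Tate module, to the periods of this basis identifies the Lubin--Tate space at infinite level with the preimage under $\delta$ of $V(\mu_{p^\infty})\smallsetminus\{0\}$ in the generic fiber.
\end{itemize}

\begin{lemma}\label{descent}
Let $E\subset\widetilde\CB$ contain $V(\CB)$. Then $\Per(E)=L^\flat$ for a geometric subfield $L\subset K$. After a change of coordinate, $\CB$ and all the elements of $E$ are defined over $\CO_L$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_H$ be the periods of a basis of the Tate module. On periods, $\delta$ is given by a power series over $k$ in the $X_i^{1/p^\infty}$. So $\Per(E)$ contains $\varepsilon-1$, where $\varepsilon\in C^\flat$ is a nontrivial compatible system of $p$-power roots of unity. This element generates $C^\flat$. Hence $\Per(E)=L^\flat$ for a geometric field $C\subset L\subset K$. By (S2), $(X_i)$ is an $L$-point of the Lubin--Tate space, and so $\CB$ descends to $\CO_L$. The last claim holds because the period map is bijective over both $L$ and $K$.
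\end{proof}

\subsection{Scales and ultraproducts}\label{ss:scales}
Fix a non-principal ultrafilter on the positive integers. Limits over $m$, and the words ``almost all $m$'', refer to it. Sequences need only be defined for almost all $m$. For sequences $\alpha,\beta$ of positive reals, write $\alpha\ll\beta$ if $\lim\alpha_m/\beta_m=0$, and $\alpha\asymp\beta$ if this limit is finite and nonzero. The classes for $\asymp$ are totally ordered.

A \emph{scale} is a sequence $\sigma_m=q^{-b_m}$, with integers $b_m\geq0$, such that either $\sigma=1$ or $\sigma\ll1$. Every bounded positive sequence is $\asymp$ to a scale. Set
\[
C_\sigma=\{(a_m)\in C^{\mathbb N}:\lim v(a_m)/\sigma_m>-\infty\}\big/\{(a_m):\lim v(a_m)/\sigma_m=+\infty\},
\]
with valuation $\lim v(a_m)/\sigma_m$. This is a geometric field, and we write $\CO_\sigma$ for its valuation ring. It has characteristic $0$ if $\sigma=1$, and characteristic $p$ otherwise. The class of a sequence is called its \emph{limit in $C_\sigma$}.

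A sequence $\CB_m$ of formal $\CO$-modules of height $h$ over $\CO_C$ has a coefficientwise limit $\CB_\sigma$ over $\CO_\sigma$. Its height is at most $h$, and may be smaller. Limits commute with evaluating power series with integral coefficients at points whose limit lies in the maximal ideal. For $\sigma=1$ the same holds for logarithms, since their derivatives have integral coefficients.

The next lemma relates an arbitrary scale to the scale $1$.

\begin{lemma}\label{frob}
Let $\sigma_m=q^{-b_m}$ be a scale and set $c=q^{-h}$.

a) The map $(a_m)\mapsto(a_m^{q^{b_m}})$ induces a ring isomorphism $\CO_\sigma/\fa_c\simeq\CO_1/\fa_c$, and hence an isomorphism of valued fields $C_\sigma^\flat\simeq C_1^\flat$.

b) There are isogenies of formal $\CO$-modules $\psi_m:\CB_m\to\CB'_m$ over $\CO_C$ with $\psi_m(T)\equiv T^{q^{b_m}}\bmod\fa_c$. Modulo $\fa_c$, the isomorphism in (a) takes $\CB_\sigma$ to the limit of the $\CB'_m$ over $\CO_1$. It takes the limit of a sequence of points $P_m$ to the limit of $\psi_m(P_m)$.
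\end{lemma}

\begin{proof}
a) The map preserves the valuations and is multiplicative. It is additive modulo $p$, and $c\leq v(p)$. It is surjective since $C$ is algebraically closed.

b) The valuations of the $q^h-1$ nonzero $\varpi$-torsion points of $\CB_m$ add up to $1$. So one of them, say $Q$, has $v(Q)\geq c$. By \cite{Lu}, the product of the translates of $T$ by the $q$ points of $\CO\cdot Q$ is an isogeny to another formal $\CO$-module of height $h$. It is congruent to $T^q$ modulo $\fa_c$. Repeat this $b_m$ times to get $\psi_m$. Since $\psi_m$ is a homomorphism, the coefficients of $\CB'_m$ are congruent to the $q^{b_m}$-th powers of those of $\CB_m$.
\end{proof}

\section{Statements and proofs}\label{s:thms}

\subsection{Nowhere density}
Let $\CG\to\CS$ be a universal family of height $n$, and let $Z\subset\CS_C$ be a closed subvariety. Let $\Sigma(Z)$ be the set of $x\in\CS(\CO_C)$ for which there is an admissible isogeny $\CG_x\to\CG_z$ with $z\in Z(C)\cap\CS(\CO_C)$. The following is Theorem \ref{pdivIntro}.

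\begin{theorem}\label{mainThm}
If $\dim Z<n-1$, then $\Sigma(Z)$ is nowhere dense in $\CS(\CO_C)$.
\end{theorem}

We prove this in \S\ref{ss:proof}, after a preparation in \S\ref{ss:rank}. First we deduce the results on Shimura varieties, in the notation of \S\ref{sss:HT}.

\begin{corollary}\label{isogCor}
Let $Z\subset\Sh_{U_0}$ be a closed subvariety with $\dim Z<n-1$. The points $x\in\Sh_{U_0}(C)$ such that $\mathbf A_x$ is $B$-linearly isogenous to $\mathbf A_z$, for some $z\in Z(C)$, form a nowhere dense set.
\end{corollary}

\begin{proof}
As $\CS$ is projective, $\Sh_{U_0}(C)=\CS(\CO_C)$. An isogeny $\mathbf A_x\to\mathbf A_z$ over $C$ extends over $\CO_C$. Modulo a suitable $\fa_\epsilon$, both abelian schemes come from $k$. The scheme of homomorphisms between two abelian varieties over $k$ is \'etale, so the isogeny also comes from $k$ modulo $\fa_\epsilon$. If it is $B$-linear, it therefore induces an admissible isogeny $\CG_x\to\CG_z$. Apply Theorem \ref{mainThm}.
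\end{proof}

\begin{proof}[Proof of Theorem \ref{mainIntro}]
The Hecke orbit of $Z$ is the image of the $G(\BA_f)$-orbit of the preimage of $Z(C)$ in $\varprojlim_{U'}\Sh_{U'}(C)$. Take $U'=U\cap U_0$. Let $Z'\subset\Sh_{U'}$ be the preimage of $Z$, and let $Z_0\subset\Sh_{U_0}$ be the image of $Z'$. Then the Hecke orbits of $Z$ and of $Z_0$ have the same preimage in $\Sh_{U'}(C)$. The transition maps are surjective local homeomorphisms on $C$-points, so a set is nowhere dense if and only if its preimage is. We may thus assume that $U=U_0$. Points in one Hecke orbit have $B$-linearly isogenous abelian varieties, and Corollary \ref{isogCor} applies.
\end{proof}

Since algebraic points are dense in $\Sh_U(C)$, we also obtain:

\begin{corollary}
Every nonempty open subset of $\Sh_U(C)$ contains a $\overline\BQ$-point which has a $p$-adic neighborhood meeting no Hecke translate of $Z$. \qed
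\end{corollary}

\begin{remark}
Admissibility cannot be dropped in Theorem \ref{mainThm}. By (S1), all fibers $\CG_x$ of connected height $1$ are isomorphic over $\CO_C$.
\end{remark}

\subsection{A lower bound for the rank}\label{ss:rank}
Fix a residue polydisc of connected height $h$, with coordinates $(u,w)$. A sequence $(x_m)$ in it is \emph{generic} if its $n-1$ coordinates have limits in the maximal ideal of $C_1$, and these limits generate a subfield of rank $n$.

\begin{proposition}\label{rankProp}
Let $(x_m)$ be generic. Let $\varphi_m:\CA_{x_m}\to\CB_m$ be isogenies of formal $\CO$-modules over $\CO_C$, and set $\CL_m=\varphi_m'(0)\CL_{x_m}$.

i) We have $\dim_F\CL_m=e$ for almost all $m$.

ii) Let $\sigma$ be a scale. Let $P^1_m,\dots,P^r_m$ be points of $\CB_m$ with $\log P^j_m\in\CL_m$ and $v(P^j_m)\asymp\sigma$, and let $P^j$ be their limits in $C_\sigma$. Assume that in every relation $\sum_j[a_j]P^j=0$ in $\CB_\sigma$, with $a_j\in\CO$, all the $a_j$ lie in $\varpi\CO$. Then every geometric subfield of $C_\sigma$ which contains the $P^j$ and the coefficients of $\CB_\sigma$ has rank at least $r$.
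\end{proposition}

\begin{proof}
Let $u$, $w_j$ and $\CA$ be the limits over $\CO_1$ of $u(x_m)$, $w_j(x_m)$ and $\CA_{x_m}$. Then $\CA$ is the specialization of $\CU$ at $u$, and has height $h$.

The elements $\log w_j$ are linearly independent over $F$. Otherwise a nontrivial $\CO$-linear combination of the points $w_j$ would vanish. One of the $w_j$ would then lie in the field generated by $u$ and the other ones. By Lemma \ref{rankLemma} (a), this field has rank at most $n-1$, contrary to genericity. Since the primitive vectors of $\CO^e$ form a compact set, there is a constant $c_0$ such that, for almost all $m$,
\begin{equation}\label{indep}
v\Big(\sum_ja_j\log w_j(x_m)\Big)\leq c_0+\min_jv(a_j)\qquad\text{for all }a\in F^e.
\end{equation}
This gives (i). For (ii) we first examine the scale $1$.

\begin{lemma}\label{topLemma}
Let $\CB$ be the limit of the $\CB_m$ over $\CO_1$. Let $\CL\subset C_1$ be the set of limits of bounded sequences with $m$-th term in $\CL_m$, and set
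\[
E=\{(P_i)\in\widetilde\CB:\log P_0\in\CL\}.
\]
Then $\rk\Per(E')\geq\dim_FE'$ for every $F$-subspace $E'\subset E$.
\end{lemma}

\begin{proof}
Dividing $\varphi_m$ by a power of $[\varpi]$ does not change $\CL_m$. So we may assume that $\ker\varphi_m$ does not contain $\CA_{x_m}[\varpi]$. It then has at most $q^{i(h-1)}$ points killed by $\varpi^i$.

We claim that $v(\varphi_m'(0))$ is bounded. There is $0<\eta\leq1$ such that all coordinates of $u(x_m)$ have valuation at least $\eta$, for almost all $m$. For every point $P$ of $\CA_{x_m}$ this gives
\[
v([\varpi]P)\geq\min\{q^hv(P),\ \eta+v(P)\}.
\]
Let $\nu_i$ be the largest valuation of a point of exact order $\varpi^i$. Then $\nu_1\leq1$ and $\nu_{i+1}\leq\max\{q^{-h}\nu_i,\nu_i-\eta\}$. Hence $\nu_i\leq c_1q^{-ih}$, with $c_1$ independent of $m$. By Weierstrass preparation, $v(\varphi_m'(0))$ is the sum of the valuations of the nonzero points of the kernel. It is therefore at most $c_1\sum_{i\geq 1}q^{-i}$, as claimed.

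So the $\varphi_m$ converge to a homomorphism $\varphi:\CA\to\CB$ with $\varphi'(0)\neq0$. By (\ref{indep}), $\CL$ is the $F$-span of the $e$ independent elements $\log\varphi(w_j)$. If $h'$ is the height of the module $\CB$, it follows that $\dim_FE=h'+e$. By Lemma \ref{descent}, $\Per(E)=L^\flat$, and we may assume that $\CB$ and the points $\varphi(w_j)$ are defined over $\CO_L$.

We now recover $(u,w)$ from $L$ and $h-h'$ further elements. Let $\ell_\CA$ and $\ell_\CB$ be the lines given by (S1). Since $\varphi'(0)\neq0$, the map $V(\varphi)$ takes $\ell_\CA$ onto $\ell_\CB$. Also $V(\varphi)$ is surjective, as otherwise (S1) would give a nonzero map from the connected group $\CB$ to an \'etale one. The line $\ell_\CA$ lies in the summand $V(\CA)\otimes_FC_1$ of $V(\CA)\otimes_{\BQ_p}C_1$. On this summand, $V(\varphi)$ is defined over $C$ and has a kernel of dimension $h-h'$. Choose a generator of $\ell_\CA$ whose image is $L$-rational. Adjoining its remaining $h-h'$ coordinates to $L$, we get a geometric subfield $L'\subset C_1$ over which $\ell_\CA$ is defined, and
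\[
\rk L'\leq\rk L+h-h'.
\]

By (S1), the module $\CA$ descends to $\CO_{L'}$. By \S\ref{sss:lazard}, so does its identification with $\CH$ modulo a suitable $\fa_\epsilon$. The universal property of $\CU$ then shows that $u$ has coordinates in $L'$. By (S1) again, $\varphi$ is a nonzero power series over $\CO_{L'}$. As $\varphi(w_j)\in L$, Weierstrass preparation on a closed disc gives $w_j\in L'$.

Genericity now gives $\rk L'\geq n$, and so
\[
\rk\Per(E)=\rk L\geq n-h+h'=\dim_FE.
\]
The field $\Per(E)$ is generated by $\Per(E')$ and $\dim E-\dim E'$ elements. We conclude by Lemma \ref{rankLemma} (a).
\end{proof}

We return to (ii). Let $K\subset C_\sigma$ be a subfield as in the statement, and let $H=h[F:\BQ_p]$. The valuations of the $p^H$ preimages under $[p]$ of a nonzero point $P$ of $\CB_m$ add up to $v(P)$. So we can extend $P^j_m$ to an element $(P^j_{m,i})_i$ of $\widetilde\CB_m$ with $v(P^j_{m,i})\geq p^{-Hi}v(P^j_m)$. In the limit we get elements $\widetilde P^j\in\widetilde\CB_\sigma$ lifting the $P^j$.

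These lifts are linearly independent over $F$. Indeed, a relation can be scaled to have coefficients in $\CO$, not all in $\varpi\CO$, and it then projects to an excluded relation among the $P^j$. The components of the $\widetilde P^j$ lie in $K$ by Weierstrass preparation. So their periods lie in $K^\flat$.

Let $\psi_m:\CB_m\to\CB'_m$ be as in Lemma \ref{frob}, and let $\CB'$ be the limit of the $\CB'_m$ over $\CO_1$. The systems $(\psi_m(P^j_{m,i}))_i$ have limits $\widetilde Q^j\in\widetilde{\CB'}$. By Lemma \ref{frob}, the data $(\CB_\sigma,\widetilde P^j)$ and $(\CB',\widetilde Q^j)$ are identified modulo $\fa_c$. Hence the $\widetilde Q^j$ are linearly independent over $F$, and their periods correspond to those of the $\widetilde P^j$ under $C_\sigma^\flat\simeq C_1^\flat$. Finally,
\[
\log\psi_m(P^j_m)\in(\psi_m\varphi_m)'(0)\,\CL_{x_m}.
\]
So Lemma \ref{topLemma} applies to the isogenies $\psi_m\varphi_m$ and to the span of the $\widetilde Q^j$. It gives $\rk K=\rk K^\flat\geq r$.
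\end{proof}

\subsection{The proof of the nowhere density theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Suppose that $\Sigma(Z)$ is dense in a neighborhood of a point $x_0$. Let $h$ be the connected height at $x_0$, and let $t_1,\dots,t_{n-1}$ be the coordinates $(u,w)$ on its residue polydisc. Choose large real numbers $\rho_i$ such that $1,\rho_1,\dots,\rho_{n-1}$ are linearly independent over $\BQ$. By density, there are points $x_m\in\Sigma(Z)$ with
\[
v\big(t_i(x_m)-t_i(x_0)\big)\longrightarrow\rho_i,\qquad1\leq i\leq n-1.
\]
The sequence $(x_m)$ is generic.

Choose integral points $z_m$ of $Z$ and admissible isogenies $\CG_{x_m}\to\CG_{z_m}$. The reductions $y_m\in\CS(k)$ of the $z_m$ have connected height $h$. By Lemma \ref{logs}, Proposition \ref{rankProp} applies with
\[
\CB_m=\CA_{z_m},\qquad\CL_m=\CL_{z_m},
\]
for any choice of isomorphisms $\CG_{y_m}\simeq\BX$. We make this choice in Step A. In Step B we produce a nonzero power series whose values at certain points tend to zero. In Step C we show that there is no such series.

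\medskip

{\bf A) Reduction to a single power series:} Almost all $y_m$ lie in one affine open $\Spec A\subset\CS$. Choose $f\in C\otimes_{\bO}A$ which vanishes on $Z$, but on no irreducible component of $\Spec(C\otimes A)$. Then $f$ does not vanish identically on any residue polydisc.

Let $\fq\subset A$ be the prime ideal of functions which vanish at almost all $y_m$. It contains $\varpi$. It is finitely generated, so almost all $y_m$ lie in $\Spec A/\fq$. The locus of connected height $h$ in $\Spec A/\fq$ is locally closed and contains almost all $y_m$, so it contains the generic point. After localizing $A$ at an element outside $\fq$, we may assume that this locus is all of $\Spec A/\fq$.

Let $D$ be the integral closure of $A/\fq$ in an algebraic closure of its fraction field. Extend each $y_m$ to a $k$-algebra homomorphism $y_m:D\to k$. A nonzero element of $D$ divides a nonzero element of $A/\fq$. Therefore
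\begin{equation}\label{genericD}
d\in D\smallsetminus\{0\}\quad\Longrightarrow\quad d(y_m)\neq0\ \text{ for almost all }m.
\end{equation}

We claim that $\CG_D\simeq\BX_D$. The ring $D$ is perfect, and all its finite \'etale covers split. As the connected height is constant, $\CG_D$ is an extension of an \'etale module by a formal module of exact height, see \cite[\S II.1]{HT}. The extension splits because $D$ is perfect. The \'etale part is constant. By Lazard's theorem the formal part is isomorphic, as a group, to the Honda law. The endomorphisms of that law are defined over $k$, so the formal part comes from a formal $\CO$-module of height $h$ over $k$. This proves the claim.

Fix such an isomorphism. Specializing it at $y_m$ fixes coordinates $(u,w)$ on the residue polydisc of $y_m$. Set $W_D=W(D)\otimes_{W(k)}\bO$. Applying \S\ref{sss:univ} to the universal deformation of $\BX$ gives a homomorphism $A\to W_D[[u,w]]$. By the uniqueness of lifts, its specialization along $y_m:W_D\to\bO$ is the expansion in the coordinates at $y_m$. So the image of $f$ is a nonzero element
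\[
f\in C\otimes_{\bO}W_D[[u,w]],\qquad\text{and}\qquad f\big(y_m,u(z_m),w(z_m)\big)=0
\]
for almost all $m$. The ring $C\otimes_{\bO}W_D[[u,w]]$ is a domain by Lemma \ref{gauss}.

\medskip

{\bf B) Changing the variables:} For each $m$, choose an $\BF_q$-basis $Y_{1,m},\dots,Y_{h,m}$ of $\CB_m[\varpi](\CO_C)$ adapted to the filtration by the valuation. This means that
\begin{equation}\label{adaptY}
v\Big(\sum_i[a_i]Y_{i,m}\Big)=\min\{v(Y_{i,m}):a_i\notin\varpi\CO\}\qquad\text{for }a_i\in\CO .
\end{equation}
It is a Drinfeld basis. All $v(Y_{i,m})$ are at most $1$, and the largest is at least $q^{-h}$.

\smallskip

{\bf B1) Sorting the Serre--Tate coordinates by scale:} Let $w_m:\CO^e\to\CB_m(\fm_C)$ be the homomorphism attached to $z_m$. By Proposition \ref{rankProp} (i), $\log\circ\, w_m$ is injective for almost all $m$. For $a\neq0$, let $\alpha(a)$ be the sequence $v(w_m(a))$. Call $a$ \emph{slow} if $\alpha(\varpi^Na)\ll1$ for every $N$.

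For slow $a$, the class of $\alpha(\varpi^Na)$ is eventually constant. Indeed, it is non-decreasing in $N$, and
\[
v([\varpi]P)=\sum_{Q\in\CB_m[\varpi]}v(P-Q).
\]
If $v(P)$ differs from all the $v(Y_{i,m})$, this sum is at most $q^hv(P)$. So the class can increase only when it is the class of one of the $h$ sequences $v(Y_{i,m})$.

Let $\sigma(a)$ be this eventual class if $a$ is slow, and set $\sigma(a)=1$ otherwise, including for $a=0$. The function $\sigma$ extends to $F^e$, is invariant under $F^\times$, and satisfies $\sigma(a+a')\geq\min\{\sigma(a),\sigma(a')\}$. It thus defines a flag of subspaces. Choose a basis $a^1,\dots,a^e$ of $F^e$ adapted to this flag, so that
\begin{equation}\label{adaptW}
\sigma\Big(\sum_j\lambda_ja^j\Big)=\min\{\sigma(a^j):\lambda_j\neq0\}\qquad\text{for }\lambda\in F^e\smallsetminus\{0\}.
\end{equation}
Multiplying by a large power of $\varpi$, we may assume that $a^j\in\CO^e$ and that:
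\begin{itemize}
\item if $a^j$ is slow, then $\alpha(a^j)$ lies in the class $\sigma(a^j)$;
\item if $a^j$ is not slow, then $v(w_m(a^j))\geq2v(p)+1$ for almost all $m$.
\end{itemize}

The map $w\mapsto(w(a^j))_j$ is an isogeny of $\CU^e$. So $W_D[[u,w]]$ is finite over the ring of power series in $u$ and the $w(a^j)$. A nonzero element of a domain which is integral over a subring has a nonzero multiple in that subring. Replacing $f$ by such a multiple, we may take the $w(a^j)$ as our variables.

From now on $w$ denotes only the slow variables $w(a^j)$, with values $w_{j,m}=w_m(a^j)$. For each of the remaining $e'$ variables, substitute $\exp_\CU(p^2s_j)$, where $s_j$ is a new variable. This series lies in $R_0[[s_j]]$, since the $i$-th coefficient of $\exp_\CU$ lies in $\frac1{i!}R_0$. The substitution multiplies the terms of lowest degree in these variables by a power of $p$, so the resulting series $g(u,w,s)$ is nonzero. We have
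\begin{equation}\label{gvanish}
g\big(y_m,u(z_m),(w_{j,m})_j,s_m\big)=0,\qquad\text{where }s_{j,m}=p^{-2}\log w_m(a^j).
\end{equation}
The $s_{j,m}$ are $F$-linearly independent elements of $\CL_m$, of valuation at least $1$.

\smallskip

{\bf B2) Removing the coordinates that tend to zero:} Let $\mu_{1,m},\dots,\mu_{e',m}$ be an $\CO$-basis of the lattice of elements of valuation at least $1$ in $\sum_jFs_{j,m}$. Then
\begin{equation}\label{adaptMu}
1\leq v\Big(\sum_ja_j\mu_{j,m}\Big)<2\qquad\text{for every primitive }a\in\CO^{e'} .
\end{equation}
Moreover $s_m=M_m\mu_m$, with $M_m\in M_{e'}(\CO)$ and $\det M_m\neq0$. Write $\mathrm{ev}_m$ for evaluation at $\big(y_m,u(z_m),(w_{j,m})_j,\mu_m\big)$.

\begin{lemma}\label{initial}
There is a nonzero $\Psi\in C\otimes_{\bO}W_D[[u,w,\mu]]$ with $\lim v(\mathrm{ev}_m\Psi)=+\infty$.
\end{lemma}

\begin{proof}
After scaling, $g$ lies in $\fB[[s]]$, where $\fB=\mathfrak n\otimes_{\bO}W_D[[u,w]]$ and $\mathfrak n\subset\CO_C$ is a finitely generated $\bO$-module. The $\CO$-module $\fB$ is torsion free and $\varpi$-adically complete. So it is the completion of a free module, and the linear forms $\fB\to\CO$ detect divisibility by powers of $\varpi$.

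For a matrix $M$ of indeterminates, write
\[
g(M\mu)=\sum_\gamma\Phi_\gamma(M)\mu^\gamma .
\]
Each $\Phi_\gamma$ is a polynomial in $M$ with coefficients in $\fB$. Let $\mathfrak J\subset\CO[M]$ be the ideal generated by the images of all the $\Phi_\gamma$ under all linear forms $\fB\to\CO$. As $\CO[M]$ is Noetherian, the $\gamma$ in a finite set $\Gamma$ suffice to generate $\mathfrak J$.

Let $c_m\in\CO$ generate the ideal $\mathfrak J(M_m)$. It is nonzero, because $g\neq0$ and $\det M_m\neq0$. All the elements $\Phi_\gamma(M_m)/c_m$ lie in $\fB$, and one of those with $\gamma\in\Gamma$ does not lie in $\varpi\fB$. For fixed $\gamma$, they lie in the intersection of $\fB$ with the $F$-span of the coefficients of $\Phi_\gamma$. This intersection is compact, so they have a limit $\Psi_\gamma\in\fB$.

Set $\Psi=\sum_\gamma\Psi_\gamma\mu^\gamma\in\fB[[\mu]]=\mathfrak n\otimes W_D[[u,w,\mu]]$. Since $\Gamma$ is finite, $\Psi\neq0$. For each $N$ and almost all $m$, the series $\Psi$ and $g(M_m\mu)/c_m$ agree modulo $\varpi^N$ in degrees less than $N$. The second series is killed by $\mathrm{ev}_m$, by (\ref{gvanish}). As $v(\mu_{j,m})\geq1$, we get $v(\mathrm{ev}_m\Psi)\geq N$.
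\end{proof}

\medskip

{\bf C) Independence of the variables:} Let $R=R_1[[w,\mu]]$. This is a regular local ring of dimension $n$. The $Y_i$, $w_j$ and $\mu_j$, which we call the \emph{variables}, form a regular system of parameters. Let
\[
\CR=R\,\widehat\otimes_{\bO}\,W_D,
\]
completed for the maximal ideal of $R$. It contains $W_D[[u,w,\mu]]$, and the Drinfeld basis $(Y_{i,m})_i$ extends $\mathrm{ev}_m$ to a homomorphism $\CR\to\CO_C$.

As an $R$-module, $\CR$ is the completion of a free module, so it is flat. If $I$ is generated by some of the variables, then $\CR/I$ is separated for the maximal ideal of $R$. Its associated graded ring is the polynomial ring over $D$ in the other variables. In particular, $\CR/I$ is a domain.

For each variable $T$, the sequence $v(\mathrm{ev}_mT)$ is positive and bounded. So it is $\asymp$ to a scale, which we call the scale of $T$; we fix one scale in each class that occurs. The largest is $1$, which occurs for some $Y_i$. For a scale $\sigma$ that occurs, let $I_\sigma\subset\CR$ be the ideal generated by the variables of larger scale. Taking limits of the $\mathrm{ev}_m$ gives a homomorphism
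\[
\mathrm{ev}_\sigma:\CR/I_\sigma\to\CO_\sigma .
\]

\smallskip

{\bf C1) Induction on the scale:} We show that $\mathrm{ev}_\sigma$ is injective, starting with the smallest scale.

Let $T_1,\dots,T_r$ be the variables of scale $\sigma$, and let $J\subset\CR/I_\sigma$ be the prime ideal they generate. An element outside $J$ maps to a unit of $\CO_\sigma$. If $\sigma$ is the smallest scale, the quotient by $J$ is $D$, and this follows from (\ref{genericD}). Otherwise the quotient by $J$ is $\CR/I_{\sigma'}$, where $\sigma'$ is the previous scale. By induction, the values of the element have valuation $O(\sigma'_m)$, and $\sigma'\ll\sigma$.

The $T_j$ map into the maximal ideal of $\CO_\sigma$. So $\mathrm{ev}_\sigma$ extends to a local homomorphism
\[
\widehat\CR_\sigma\to\CO_\sigma,
\]
where $\widehat\CR_\sigma$ is the completion of the localization of $\CR/I_\sigma$ at $J$. By flatness, the $J$-adic associated graded ring of $\CR/I_\sigma$ is a polynomial ring in $T_1,\dots,T_r$ over the quotient by $J$. Hence $\widehat\CR_\sigma$ is a complete regular Noetherian local ring of dimension $r$, and $\CR/I_\sigma$ injects into it.

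We attach a point of $\CU$ to each variable: the point $Y_i$ to $Y_i$, the point $w_j$ to $w_j$, and the point $\exp_\CU(p^2\mu_j)$ to $\mu_j$. Let $P^j_m$ be the value under $\mathrm{ev}_m$ of the point attached to $T_j$. It is a point of $\CB_m$ with $\log P^j_m\in\CL_m$ and $v(P^j_m)\asymp\sigma$.

Consider a relation $\sum_j[a_j]P^j=0$ among the limits in $\CB_\sigma$. Multiplying by $\varpi$ removes the points $Y_i$. If $\sigma\ll1$, the remaining points are slow variables of scale $\sigma$. By (\ref{adaptW}), a nontrivial combination of them has valuation $O(\sigma_m)$, so its limit is nonzero. If $\sigma=1$, the remaining points are the $\exp(p^2\mu_j)$, and a nontrivial combination has nonzero logarithm by (\ref{adaptMu}). In both cases the coefficients of these points vanish. By (\ref{adaptY}), the coefficients of the $Y_i$ then lie in $\varpi\CO$.

So Proposition \ref{rankProp} (ii) applies to the subfield $K_\sigma\subset C_\sigma$ generated by the image of $\widehat\CR_\sigma$. It gives
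\begin{equation}\label{rankr}
\rk K_\sigma\geq r .
\end{equation}
A proper quotient of $\widehat\CR_\sigma$ has dimension less than $r$. By Lemma \ref{rankLemma} (c), the map $\widehat\CR_\sigma\to\CO_\sigma$ is therefore injective, and so is $\mathrm{ev}_\sigma$. This completes the induction.

\smallskip

{\bf C2) Coefficients in $C$:} Take $\sigma=1$, so that $I_\sigma=0$. Write $\widehat\CR$ for the corresponding complete local ring, and $r$ for its dimension. We have inclusions of domains
\[
\CR_0:=W_D[[u,w,\mu]]\subset\widehat\CR\subset\CO_1 .
\]
By Lemma \ref{initial}, the induced map $C\otimes_{\bO}\widehat\CR\to C_1$ kills the nonzero element $\Psi\in C\otimes_{\bO}\CR_0$.

The ring $C\otimes\CR_0$ is a domain by Lemma \ref{gauss}, and $C\otimes\mathrm{Frac}\,\widehat\CR$ is free over its localization $C\otimes\mathrm{Frac}\,\CR_0$. So $\Psi$ is not a zero divisor in $C\otimes\widehat\CR$.

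By Cohen's structure theorem, $\widehat\CR$ is finite over a subring $\Lambda[[\tau_1,\dots,\tau_{r-1}]]$. Here $\Lambda$ is a complete discrete valuation ring over $\bO$ with uniformizer $\varpi$, obtained by tensoring a Cohen subring with $\bO$ over $W(k)$. Take an equation of integral dependence of least degree for $\Psi$ over $C\otimes\Lambda[[\tau]]$. Its constant term $\Psi_0$ is nonzero, because $\Psi$ is not a zero divisor. It is a multiple of $\Psi$, so it maps to zero in $C_1$.

Let $K_0\subset C_1$ be the subfield generated by $\Lambda$. It contains $C$ and has rank $1$. By Lemma \ref{gauss}, we may scale $\Psi_0$ so that it lies in $\CO_C\otimes\Lambda[[\tau]]$ and has nonzero image in $(\Lambda/\varpi)[[\tau]]$. It then defines a nonzero power series over $\CO_{K_0}$ which vanishes at $(\tau_1,\dots,\tau_{r-1})\in\fm_{C_1}^{r-1}$. If $r=1$, this is absurd. If $r>1$, Lemma \ref{rankLemma} (b) shows that the subfield generated by $K_0$ and the $\tau_i$ has rank at most $r-1$. But this subfield contains $\widehat\CR$, contrary to (\ref{rankr}).

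Hence $\Sigma(Z)$ is not dense in any nonempty open set.
\end{proof}

\section{Further questions}\label{s:questions}

\begin{itemize}
\item[1)] Can the argument be extended to other Shimura varieties of Hodge type? We used that $\CG$ has dimension one in three places: a Drinfeld basis is a regular system of parameters, Frobenius lifts to an isogeny at every point (Lemma \ref{frob}), and the normalized isogenies converge to a homomorphism which is bijective on Lie algebras over $C_1$ (Lemma \ref{topLemma}). Unitary groups of signature $(1,n-1)$ at an inert place, and orthogonal groups, seem the natural next cases.

\item[2)] Theorem \ref{mainThm} does not require $\CS$ to be proper, but it only concerns integral points. For a non-compact unitary Shimura variety of signature $(1,n-1)$, is the Hecke orbit of $Z$ also nowhere dense among the points of bad reduction?

\item[3)] Our proof is not effective. Given a ball of radius $\epsilon$, can one bound from below, in terms of $\epsilon$ and the degree of $Z$, the radius of some smaller ball in it which misses the Hecke orbit of $Z$?
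\end{itemize}

\end{document}
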